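\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title[Magnetic resolvent estimates at critical regularity]{Resolvent estimates for magnetic Hamiltonians at the critical Sobolev regularity and applications}
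\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the non-trapping resolvent estimate for the magnetic Hamiltonian on $\RR^n$, $n\ge2$, with an arbitrary vector potential in the scale invariant space $\dot H^{n/2-1}$, and we show that this regularity is optimal. In the plane the result covers every square integrable potential, and at high energy Aharonov--Bohm solenoids may be added. We deduce resonance-free strips and local smoothing without loss.
\end{abstract}
\maketitle

\section{Introduction}
How singular can a magnetic potential be before it traps waves of high frequency? We consider this question for
\[
P_A=(D-A)^2\ \text{ on } L^2(\RR^n;\mathbb C^N),\qquad D=-i\nabla,\quad n\ge2,
\]
where $A_1,\dots,A_n$ take values in the Hermitian matrices. The usual magnetic Hamiltonian is the case $N=1$. Put $R_A(\lambda)=(P_A-\lambda^2)^{-1}$ and
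\[
\|f\|_{\dot\BB}=\sum_{j\in\mathbb Z}2^{j/2}\|f\|_{L^2(2^j\le|x|<2^{j+1})},\qquad
\|u\|_{\dot\BB^*}=\sup_{R>0}R^{-1/2}\|u\|_{L^2(B(0,R))}.
\]
The answer, on the Sobolev scale, is given by the next two theorems.

\begin{theorem}\label{main}
Let $A\in\dot H^{n/2-1}(\RR^n)$. Then $P_A$ has no singular continuous spectrum, and its eigenfunctions span a finite dimensional space. If $\Pi$ projects onto the orthogonal complement of that space, then for $f\in L^2\cap\dot\BB$,
\begin{equation}\label{res}
\|R_A(\lambda)\Pi f\|_{\dot\BB^*}\le C|\lambda|^{-1}\|f\|_{\dot\BB}\qquad\text{for all }\im\lambda>0.
\end{equation}
For large $|\lambda|$ the projection can be omitted. If $\|A\|_{\dot H^{n/2-1}}\le\epsilon_0(n,N)$, then $\Pi=\mathrm{Id}$ and $C$ depends only on $n$ and $N$.
\end{theorem}

No smallness, pointwise bound, gauge condition or hypothesis at zero energy is required. For $n=2$ the assumption is $A\in L^2$. Locally this says no more than that smooth functions have finite magnetic energy.

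\begin{theorem}\label{sharp}
For $N=1$ and each $n\ge2$ there is a compactly supported potential $A$, smooth outside the origin, with
\[
A\in W^{\sigma,p}\quad\text{whenever } 1<p<\infty,\quad 0\le\sigma<\frac{n-1}{p}-\frac12,
\]
and with the following property. For some $\chi\in C_c^\infty$ and $\lambda_k\to\infty$, the quantity $\sup_{\eta>0}\|\chi(P_A-\lambda_k^2-i\eta)^{-1}\chi\|_{L^2\to L^2}$ grows faster than any power of $\lambda_k$. (For $n=2$, $P_A$ is the Friedrichs extension from the punctured plane.)
\end{theorem}

\begin{remark}
This potential lies in $H^\sigma$ for every $\sigma<n/2-1$. It also lies in all the scale invariant spaces $\dot W^{n/p-1,p}$ with $2<p\le n$, including $L^n$ when $n\ge3$. For $1<p\le2$ these spaces embed in $\dot H^{n/2-1}$. Thus, for $1<p\le n$, membership in $\dot W^{n/p-1,p}$ rules out trapping exactly when $p\le2$.
\end{remark}

The Aharonov--Bohm potential $A^\alpha(x)=\alpha(-x_2,x_1)/|x|^2$ misses $L^2(\RR^2)$ by a logarithm. It can nevertheless be included at high energy.

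\begin{theorem}\label{AB}
Let $n=2$, $N=1$, let $\Sigma\subset\RR^2$ be any finite set, and let
\[
A=A'+\sum_{p\in\Sigma}A^{\alpha_p}(\cdot-p),\qquad A'\in L^2(\RR^2),\quad\alpha_p\in\RR\setminus\mathbb Z.
\]
Then the Friedrichs extension from $\RR^2\setminus\Sigma$ satisfies \eqref{res}, without $\Pi$, for large $|\lambda|$.
\end{theorem}

We give two applications. Write $\dom^\sigma$ for the domain of $P_A^{\sigma/2}$.

\begin{corollary}\label{strip}
If $A\in\dot H^{n/2-1}$ has compact support, then for every $M>0$ there is $\mu_0$ such that $P_A$ has no resonances in $\{\re\lambda\ge\mu_0,\ \im\lambda\ge-M\}$.
\end{corollary}

\begin{corollary}\label{smooth}
In the setting of Theorem \ref{main},
\begin{equation}\label{gls}
\sup_{R>0}\frac1R\int_\RR\|P_A^{1/4}e^{-itP_A}\Pi u_0\|^2_{L^2(B(0,R))}\,dt\le C\|u_0\|_{L^2}^2 .
\end{equation}
In the setting of Theorem \ref{main} or \ref{AB}, for $\chi\in C_c^\infty(\RR^n)$ and $T>0$,
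\begin{equation}\label{lls}
\int_0^T\|\chi e^{-itP_A}u_0\|^2_{\dom^{1/2}}\,dt\le C_T\|u_0\|_{L^2}^2 .
\end{equation}
\end{corollary}

Our starting point is the work of Yang \cite{Y} on solenoids with no three collinear and $A'=0$. It contains the high energy cutoff resolvent estimate, a logarithmic resonance-free region and local smoothing. Yang--Zhang \cite{YZ} made the smoothing global in time. For large potentials without special structure, the non-trapping estimate was proved by Erdo\u gan--Goldberg--Schlag \cite{EGS} when $A$ is continuous and of short range, and by Vodev \cite{V} for bounded $A$ with suitable decay; see also \cite{DA,MPS,LSV}. Unbounded potentials were treated in \cite{FV,BVZ} under smallness conditions on the tangential part of the field. To our knowledge, neither the high energy estimate nor the limiting absorption principle was known in $\dot H^{n/2-1}$, even for small norm.

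A bound on the size of the perturbation cannot suffice. In the plane, electric potentials of arbitrarily small $L^2$ norm can have the embedded eigenvalue $1$ \cite{IJ,FS}. We therefore estimate only the \emph{force} that $A$ exerts on a solution. The force pairs $A$ with one derivative of the current. We then show that the current of the perturbed solution lies in $\dot H^{2-n/2}$, which is exactly the dual space. This bilinear estimate comes from integrating $2\times2$ minors of the stress tensor. Its error terms are again forces, so the two estimates close.

The identity behind the bilinear estimate is a stationary version of the interaction Morawetz identities \cite{CKSTT,CGT}, in the Radon transform form of Planchon--Vega \cite{PV}. The use of determinants belongs to compensated compactness; see Serre \cite{Se}. Interaction estimates with a magnetic field appear in \cite{CCL}. Bootstrapping bilinear $L^2$ bounds uniformly over translations is an idea of Ifrim--Tataru \cite{IT}. The compactness argument in Section \ref{sec_res} follows the scheme of Agmon \cite{Ag}, and Theorem \ref{sharp} is a magnetic version of the waveguides of Smith--Sogge \cite{SS}.

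Section \ref{sec_pre} collects preliminaries, and Section \ref{sec_bil} proves the force and bilinear estimates. Theorem \ref{main} and Corollary \ref{strip} are proved in Section \ref{sec_res}, Theorem \ref{AB} in Section \ref{sec_AB}, and Corollary \ref{smooth} in Section \ref{sec_ls}. Appendix \ref{app} contains the example.

\subsection*{Future Directions}
We expect that $\Pi=\mathrm{Id}$ always holds in Theorem \ref{main}, but we do not prove this for large potentials. It appears to require a Carleman estimate at infinity adapted to $\dot H^{n/2-1}$. It is also natural to ask whether $C$ can be bounded in terms of the norm of $A$ alone.

\section{Preliminaries}\label{sec_pre}
We put $d=n-1$ and $s=n/2-1$, so that $\dot H^s\subset L^n$. The $L^2$ norm is $\|\cdot\|$, and $a^h=a(\cdot-h)$. We fix a smooth cutoff $0\le\theta\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

\subsection{Operators and domains}
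Let $D_A=D-A$. The operator $P_A$ is defined by the form $\|D_Au\|^2$ on $\dom^1$, the closure of the test functions in $\|u\|_{1,A}=\|u\|+\|D_Au\|$. We use Kato's inequalities
\begin{equation}\label{kato}
|\nabla|u||\le|D_Au|,\qquad|(P_A+1)^{-1}f|\le(1-\Delta)^{-1}|f|.
\end{equation}
(See \cite{HSU}. The second follows by testing the equation with $\varphi u(|u|^2+\tau^2)^{-1/2}$, $\varphi\ge0$, and letting $\tau\to0$.) If $(P_A-1)u=f$ and $\varphi$ is a smooth cutoff, then
\begin{equation}\label{cacc}
\begin{gathered}
(P_A-1)\varphi u=\varphi f+2D\varphi\cdot D_Au+(D^2\varphi)u,\\
\|\varphi D_Au\|\lesssim\|\varphi f\|+\|(|\varphi|+|\nabla\varphi|)u\|.
\end{gathered}
\end{equation}
In the first identity $A$ may be changed outside $\supp\varphi$.

Suppose that $u_k$ and $D_{A_k}u_k$ are bounded in $L^2_{\rm loc}(\RR^n)$, and $A_k$ in $L^2_{\rm loc}(\RR^n\setminus0)$. Then $u_k$ is bounded in $W^{1,1}_{\rm loc}(\RR^n\setminus0)$ and $|u_k|$ in $H^1_{\rm loc}(\RR^n)$. Hence a subsequence converges in $L^2_{\rm loc}(\RR^n)$. If also $(P_{A_k}-1)u_k\to0$ in $L^2$, the limit solves $(P_A-1)u=0$ weakly on any open set where $A_k\to A$ in $L^2_{\rm loc}$. We call this \emph{local compactness}.

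\subsection{Norms and scaling}
Let $\BB,\BB^*$ be the inhomogeneous versions of $\dot\BB,\dot\BB^*$, in which the unit ball counts as one dyadic piece. Set
\begin{gather*}
\|u\|_\MM=\sup_{x\in\RR^n,\,R\ge1}R^{-1/2}\|u\|_{L^2(B(x,R))},\qquad a^\sharp=\la\cdot\ra^{-n-2}*|a|,\\
\NN(u,f)=\|f\|^2+\int f^\sharp u^\sharp .
\end{gather*}
We have $a^{\sharp\sharp}\lesssim a^\sharp$, $(a^\sharp)^2\lesssim(|a|^2)^\sharp$, and $|m(D)a|\lesssim a^\sharp$ for $m\in C_c^\infty$. Translation by $h$ has norm $O(\la h\ra^{1/2})$ on $\BB$ and $\BB^*$, so $\sharp$ is bounded on these spaces, as well as on $L^2$ and $\MM$.

Let $A_\mu(x)=\mu^{-1}A(x/\mu)$. This scaling preserves the $\dot H^s$ norm. To prove \eqref{res} at $\lambda^2=\mu^2(1+i\eta)$, $0<|\eta|\le1$, for data in a spectral subspace, it suffices to prove
\begin{equation}\label{unit}
\|u\|_{\BB^*}\le C\|f\|_\BB,\qquad(P_{A_\mu}-1-i\eta)u=f,
\end{equation}
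for data in the rescaled subspace. Indeed, \eqref{res} is scale invariant. Moreover, with $G=(P_{A_\mu}+1)^{-1}$,
\[
(P_{A_\mu}-z)^{-1}=G+(z+1)G^2+(z+1)^2G(P_{A_\mu}-z)^{-1}G.
\]
By \eqref{kato}, the inclusion $H^1\subset\dot\BB^*$ and the exponential decay of the free kernel, $G$ maps $\dot\BB\to\BB\cap\dot\BB^*$ and $\BB^*\to\dot\BB^*$, uniformly in the potential. For the remaining $\lambda$ we rescale to $|\lambda|=1$ and use the same formula with the $L^2$ bound on the resolvent.

The equation in \eqref{unit} gives $|\eta|\|u\|^2\le|\la f,u\ra|$, and therefore
\begin{equation}\label{Nbound}
\NN(u,f+i\eta u)\lesssim\|f\|_\BB^2+\|f\|_\BB\|u\|_{\BB^*}.
\end{equation}

Call a potential \emph{regular of size $c$} if, for some $x_0$,
\[
|A(x)|+\la x-x_0\ra|\nabla A(x)|\le c\la x-x_0\ra^{-3/4}.
\]
Let $\|A\|_*$ be the infimum of $\|A'\|_{\dot H^s}+\sum c_k$ over all ways of writing $A$ as a potential $A'$ plus finitely many regular potentials of sizes $c_k$. If $a\in C_c^\infty$, then $a_\mu$ is regular of size $O(\mu^{-1/4})$. By density,
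\begin{equation}\label{small}
\|A_\mu\|_*\to0\quad\text{as }\mu\to\infty,\qquad A\in\dot H^s .
\end{equation}

\subsection{A Hardy inequality}
Let $d\ge2$ and $\hat y=y/|y|$ for $y\in\RR^d$. The Riesz transforms are bounded on $L^2(|\xi|^{2\sigma}d\xi)$ for $|\sigma|<d/2$ \cite{St}. Equivalently, multiplication by $\hat y$ is bounded on $\dot H^\sigma(\RR^d)$ in this range, which contains $s$ and $s-1$. For $0\le\rho\in L^1\cap L^\infty$ this implies
\begin{equation}\label{hardy}
\sup_{y_0}\int_{\RR^d}\frac{|a|\rho}{|y-y_0|}\,dy\lesssim\|a\|_{\dot H^s(\RR^d)}\|\rho\|_{\dot H^{1-s}(\RR^d)}.
\end{equation}
To see this, replace $|a|$ by its majorant $b=|D|^{-s}\big||D|^sa\big|$, which has the same $\dot H^s$ norm as $a$, and use $(d-1)b/|y|=\dv(b\hat y)-\hat y\cdot\nabla b$.

\section{The force and the current}\label{sec_bil}
Fix $0<\delta\le1/2$. (Outside Section \ref{sec_AB}, $\delta=1/2$.) Constants denoted $C_0$ depend only on $n,N,\delta$. Let $\kappa\le\delta/100$ be small in terms of them. Choose finitely many unit vectors $e_i$ and real $\chi_i\in C_c^\infty(B(e_i,\kappa))$ with $\sum\chi_i=1$ near the unit sphere. Other constants may depend on these choices.

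A unit vector $e$ determines coordinates $t=x\cdot e$ and $y\in e^\perp\simeq\RR^d$. We call $e$ \emph{admissible for $i$} if $|e\cdot e_i|\ge\delta$. For $u$ in the domain of $P_A$ put
\[
f=(P_A-1)u,\quad v_i=\chi_i(D)u,\quad v=\sum v_i,\quad w=u-v,\quad g_i=(D^2-1)v_i,
\]
and $\NN=\NN(u,f)$. This section proves the following estimate.

\begin{proposition}\label{key}
There is $\epsilon_0>0$ such that, if $\epsilon=\|A\|_*\le\epsilon_0$, then
\begin{equation}\label{apriori}
\|u\|_\MM^2+\|w\|^2\lesssim\NN.
\end{equation}
Moreover, for $e$ admissible for $i$ and $R\ge1$,
\begin{equation}\label{slab}
\frac1R\int_{R<t<2R}|v_i|^2\lesssim\int_{t>R/4}f^\sharp u^\sharp+(\epsilon+R^{-2})\NN .
\end{equation}
\end{proposition}

\subsection{The quantities to be estimated}
For a smooth symbol $m$, let $m[a,b]$ be obtained by inserting $m(\xi,\eta)$ in the Fourier representation of $a\otimes\bar b$. Here $\xi$ and $\eta$ are the frequencies of $a$ and $b$, so the output frequency is $\xi-\eta$. On bounded frequency sets we can cut off $m$, and then
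\begin{equation}\label{super}
m[a,b]=\iint k(h,h')\,a^h\otimes\overline{b^{h'}}\,dh\,dh'
\end{equation}
with $k$ Schwartz. The current $J(a,b)=Da\otimes\bar b+a\otimes\overline{Db}$ has symbol $\xi+\eta$. Write $\tn a=\||D_y|^{-s}a\|_{L^2(\RR^n)}$ and define
\begin{gather*}
\Phi_{i,e}=\sup_t\|v_i(t,\cdot)\|_{L^2_y}^2,\qquad Y_{i,e}=\sup_h\tn{\nabla(v_i\otimes\overline{v_i^h})},\\
X=\sup_{i,j,h}\|J(v_i,v_j^h)\|_{\dot H^{1-s}(\RR^n)}.
\end{gather*}
Let $\Phi$ and $Y$ be the suprema of $\Phi_{i,e}$ and $Y_{i,e}$ over admissible pairs, and set
\[
Z=\Phi+X+Y+\|f\|^2.
\]
Since $v_i\in L^2$ has compact spectrum and $2s<d$, $Z$ is finite. We shall prove $Z\lesssim\NN$.

Put $\varrho_i=(|v_i|^2)^\sharp$ and $\varrho=\sum\varrho_i$. Dividing the symbol by $e_i\cdot(\xi+\eta)$ and using \eqref{super}, we get
\begin{equation}\label{near}
\|m[v_j^h,v_i]\|_{\dot H^{1-s}}\lesssim X\quad\text{if }|e_i-e_j|\le\delta/2 .
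\end{equation}
Together with the definition of $\Phi$, this gives
\begin{equation}\label{rho}
\|\varrho\|_{\dot H^{1-s}}\lesssim X,\qquad\varrho\lesssim\Phi,\qquad\int_{B(x,r)}\varrho\lesssim r\Phi,\qquad\|\varrho\|_{L^4}\lesssim Z\ \text{ if }n=2 .
\end{equation}
For the last bound, apply the one-dimensional inequality $\|\rho\|_{L^4}^4\lesssim\|\rho\|_{L^1}^2\|\rho'\|_{L^2}^2$ to $|v_i(t,\cdot)|^2$ with $e=e_i$, and integrate in $t$. We also have
\begin{equation}\label{trace}
\int|A|^2\varrho\lesssim\epsilon^2\Phi .
\end{equation}
For a regular potential, and for the frequencies $\ge1$ of a potential in $\dot H^s$, this is immediate from \eqref{rho}. A Littlewood--Paley piece $a$ at frequency $\nu\le1$ satisfies $|a|^2\lesssim\nu^n\la\nu\,\cdot\ra^{-n-2}*|a|^2$. Hence $\int|a|^2\varrho\lesssim\nu^{n-1}\Phi\|a\|^2\lesssim\nu\Phi\|a\|_{\dot H^s}^2$, and the square roots are summable.

\begin{lemma}\label{ell}
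For small $\epsilon$, $\|w\|_{1,A}+\sum\|g_i\|\lesssim\|f\|+\epsilon\Phi^{1/2}$.
\end{lemma}
\begin{proof}
Since $\|A\psi\|\lesssim\epsilon\|\psi\|_{H^2}$, we may test the equation with $\psi\in H^2$. This gives
\begin{equation}\label{weak}
\begin{split}
\la u,(D^2-1)\psi\ra=\la f,\psi\ra&+\la Av,D\psi\ra+\la A\cdot Dv,\psi\ra\\
&+\la D_Aw-Av,A\psi\ra+\la Aw,D\psi\ra .
\end{split}
\end{equation}
By \eqref{kato}, the norms of $w$ in $L^2$ and $L^{2n/(n-1)}$ are $O(\|w\|_{1,A})$. Also $A$ has norm $O(\epsilon)$ in $L^n+L^\infty$. With \eqref{trace} we obtain
\[
\|(D^2-1)u\|_{H^{-2}}\lesssim E:=\|f\|+\epsilon\Phi^{1/2}+\epsilon\|w\|_{1,A}.
\]
Thus $\|w\|+\sum\|g_i\|\lesssim E$. Testing the equation with $w$ gives
\[
\|D_Aw\|^2=\|w\|^2+\Big\la f-\sum g_i,w\Big\ra+\la Av,D_Aw\ra+\la A\cdot Dv,w\ra .
\]
So $\|w\|_{1,A}\lesssim E$, and the last term of $E$ can be absorbed.
\end{proof}

\subsection{The force}
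For a vector valued $U\in H^\infty$ define the stress tensor and the force by
\[
S_{kl}=\re(\partial_kU\cdot\overline{\partial_lU}),\qquad T_{kl}=S_{kl}-\tfrac14\delta_{kl}\Delta|U|^2,\qquad F_k=\sum_l\partial_lT_{kl}.
\]
With $g=(D^2-1)U$, differentiation gives
\begin{equation}\label{F}
F_k=-\re(g\cdot\overline{\partial_kU})+\tfrac12\partial_k\re(g\cdot\overline U).
\end{equation}

\begin{definition}\label{weight}
A real Lipschitz function $\phi$ is an \emph{$e$-weight} if $|\phi|,|\nabla\phi|\le1$ and $|\nabla\phi|\le\beta(t)+\Psi(t,y)$, where $\|\beta\|_{L^2(\RR)}\le1$ and:
\begin{itemize}
\item if $n=2$, $\|\Psi\|_{L^4}\le1$;
\item if $n\ge3$, $\Psi(t,\cdot)=|y|^{-1}*q_t$ with $q_t\ge0$ and $\|q_t\|_{L^1}\le1$.
\end{itemize}
If $n=3$ we also require that multiplication by $\phi(t,\cdot)$ have norm at most $1$ on $\dot H^{1/2}(\RR^2)$ for each $t$.
\end{definition}
This class is invariant under translations.

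\begin{lemma}\label{force}
If $e$ is admissible for $i$ and $\phi$ is an $e$-weight, then
\[
\Big|\int\phi F_k(v_i)\Big|\lesssim\int|\phi|\,(\chi_i(D)f)^\sharp v_i^\sharp+\epsilon Z\lesssim\NN+\epsilon Z.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: reduction to a commutator.}
Let $a=\chi_i(D)$, $b=D_k\chi_i(D)$, and let $\Gamma=i(a\phi b+b\phi a)$, a skew-adjoint operator. By \eqref{F},
\[
\int\phi F_k(v_i)=-\tfrac12\re\la u,(D^2-1)\Gamma u\ra .
\]
Apply \eqref{weak} with $\psi=\Gamma u$. The term $\la f,\psi\ra$ gives the integral in the statement. Since $|\psi|+|D\psi|\lesssim\varrho^{1/2}$, the second line of \eqref{weak} is $O(\epsilon Z)$ by \eqref{trace} and Lemma \ref{ell}. Since $\|\Gamma w\|_{H^1}\lesssim\|w\|$, replacing $\psi$ by $\Gamma v$ in the two remaining terms also costs $O(\epsilon Z)$. With $W_A=A\cdot D+D\cdot A$, we are left with
\[
\re\la W_Av,\Gamma v\ra=\tfrac12\la[W_A,\Gamma]v,v\ra .
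\]
This is linear in $A$ and involves only the frequencies $\le3$ of $A$. We may therefore assume that $A$ has spectrum in $B(0,4)$, and that it is either regular of size $O(\epsilon)$ or of norm $O(\epsilon)$ in $\dot H^s$.

Expand the commutator by the Leibniz rule. We have $[W_A,\phi]=-2iA\cdot\nabla\phi$. If $\check b$ is the convolution kernel of $b$, then
\[
[W_A,b]v=\int\check b(h)W_{A-A^h}v^h\,dh,\qquad A-A^h=\int_0^1(h\cdot\nabla A)^{\tau h}\,d\tau,
\]
and likewise for $a$. Both $av$ and $bv$ have the form $V=m(D)v_i$ with $m$ smooth, and our assumptions on $A$ are translation invariant. It therefore suffices to prove
\begin{equation}\label{typeA}
\int|A||\nabla\phi|(\varrho_i\varrho_j)^{1/2}\lesssim\epsilon Z
\end{equation}
for $j=i$, and, for all $j,l,h$,
\begin{equation}\label{typeB}
|\la W_{\partial_lA}v_j^h,\phi V\ra|\lesssim\la h\ra^{n+2}\epsilon Z .
\end{equation}

\emph{Step 2: proof of \eqref{typeA}.}
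When $A\in\dot H^s$ and $n\le3$ we prove it for all $j$. As $\|\varrho_i\|_{L^\infty_tL^1_y}\lesssim\Phi$, the contribution of $\beta$ is at most
\[
\Big(\int|A|^2\varrho\Big)^{1/2}\Big(\int\beta^2\varrho_i\Big)^{1/2}\lesssim\epsilon\Phi.
\]

Consider the contribution of $\Psi$ for $A\in\dot H^s$. If $n=2$ it is at most $\|A\|\|\Psi\|_{L^4}\|\varrho\|_{L^4}\lesssim\epsilon Z$. If $n\ge3$, \eqref{hardy} bounds it by a constant times
\[
\|A\|_{L^2_t\dot H^s_y}\|\varrho_i+\varrho_j\|_{L^2_t\dot H^{1-s}_y}.
\]
The first factor is $O(\epsilon)$. The second is $O(Y)$ for $j=i$. It is $O(X)$ for all $j$ when $n=3$, because then $1-s\ge0$.

Now let $A$ be regular, with center $(t_0,y_0)$. If $n=2$, H\"older's inequality and \eqref{rho} give
\[
\int|A|\Psi\varrho\le\|\Psi\|_{L^4}\Big(\int|A|^{3/2}\varrho\Big)^{2/3}\|\varrho\|_{L^4}^{1/3}\lesssim\epsilon Z.
\]
If $n\ge3$, split the kernel $|y|^{-1}$ at radius $r$ and apply \eqref{hardy} to a cutoff at that scale, whose $\dot H^s(\RR^d)$ norm is $Cr^{1/2}$. This gives
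\[
\int\Psi\varrho_i\,dy\lesssim r^{-1}\Phi+r^{1/2}\|\varrho_i(t,\cdot)\|_{\dot H^{1-s}_y}.
\]
Take $r=\la t-t_0\ra^{1/3}$, multiply by $\epsilon\la t-t_0\ra^{-3/4}$ and integrate. The result is $O(\epsilon(\Phi+Y))$.

\emph{Step 3: proof of \eqref{typeB}.}
The left side is $O(\la h\ra^{n+2}\int|\nabla A|\varrho)$. By \eqref{rho} this settles the regular case. It also settles $A\in\dot H^s$ for $n\ge4$, since $s\ge1$ and $|\nabla A|$ has a majorant of norm $O(\epsilon)$ in $\dot H^{s-1}$.

Let $n\le3$ and $A\in\dot H^s$. Because its spectrum is bounded, $\partial_lA$ has norm $O(\epsilon)$ in both $L^2$ and $\dot H^s$. The term of \eqref{typeB} in which $D$ falls on $\phi$ is covered by \eqref{typeA} for $\partial_lA$. The other term is
\[
\int\phi\,\partial_lA:J,\qquad J=J(v_j^h,V),
\]
where the colon denotes contraction of all indices. If $|e_i-e_j|>\delta/2$, the spectrum of $J$ lies in a fixed annulus. Then $\|J\|\lesssim X$ and we are done.

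Otherwise integrate by parts. The term with $\partial_l\phi$ is covered by \eqref{typeA}, which leaves $\int\phi A:\partial_lJ$. On the relevant frequencies $|(\xi+\eta)_t|\ge\delta$, and
\[
(\xi-\eta)_t=\frac{(|\xi|^2-1)-(|\eta|^2-1)-(\xi-\eta)_y\cdot(\xi+\eta)_y}{(\xi+\eta)_t}.
\]
Hence $\partial_lJ=\dv_yJ'+J''$, where $J'$ has the form in \eqref{near} and
\[
|J''|\lesssim\la h\ra^{n+2}(g_i^\sharp+g_j^\sharp)\varrho^{1/2}.
\]
The contribution of $J'$ is at most $C\|\phi A\|_{L^2_t\dot H^s_y}\|J'\|_{L^2_t\dot H^{1-s}_y}\lesssim\epsilon X$, by Definition \ref{weight}. That of $J''$ is controlled by \eqref{trace} and Lemma \ref{ell}.
\end{proof}

\subsection{The bilinear estimate}
\begin{lemma}\label{bil}
With $\Xi=Z(\NN+\epsilon Z)$, we have $X^2+Y^2\lesssim\Xi$.
\end{lemma}
\begin{proof}
Let $e$ be admissible for both $i$ and $j$. Put $U=(v_i,v_j^h)$ and $\rho=|U|^2$, and form $S,T,F$ from $U$. For $\omega\in\mathbb S^{d-1}$, let $\tilde a(t,\sigma)$ be the integral of $a(t,\cdot)$ over the hyperplane $y\cdot\omega=\sigma$. (If $d=1$, then $\omega=\pm1$ and the hyperplane is a point.) Below, $\iint$ denotes integration in $t,\sigma,\omega$. Plancherel's theorem in polar coordinates gives
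\begin{equation}\label{radon}
\iint|\tilde a|^2=c_d\tn a^2,\qquad\iint|\nabla_{t,\sigma}\tilde a|^2=c_d\tn{\nabla a}^2.
\end{equation}
For vectors and tensors we keep only the components along $e$ and $\omega$, labelled $t$ and $\sigma$. Then $\tilde T=\tilde S-\frac14(\Delta\tilde\rho)\,\mathrm{Id}$ is a $2\times2$ matrix with divergence $\tilde F$.

\emph{Step 1: the integral of $\det\tilde T$.}
Put $\phi_k=\frac12\operatorname{sgn}*_\sigma\tilde T_{tk}$ for $k=t,\sigma$. The divergence equations give
\[
\frac d{dt}\int\phi_t\tilde T_{t\sigma}\,d\sigma=\int\big(\det\tilde T+\phi_t\tilde F_\sigma-\phi_\sigma\tilde F_t\big)d\sigma .
\]
There are no boundary terms at $t=\pm\infty$, since $U\in H^\infty$. The integral of $\omega\operatorname{sgn}(\omega\cdot y)$ over the sphere is a multiple of $\hat y$. Hence, with convolutions in $y$,
\begin{equation}\label{inter}
\iint\det\tilde T=c_d'\sum_{l=1}^d\int_{\RR^n}\big((\hat y_l*T_{tl})F_t-(\hat y_l*T_{tt})F_l\big).
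\end{equation}

Each function $\phi=\hat y_l*T_{tk}$ is $O(Z)$ times an $e$-weight. Indeed, $T$ and $\nabla T$ are $O(\Phi)$ in $L^\infty_tL^1_y$. This bounds $\phi$ and $\nabla\phi$, and for $n=3$ it bounds the multiplier norm, because $\hat y$ is a multiplier. Moreover,
\[
\nabla_y\phi=(\nabla\hat y_l)*T_{tk},\qquad\partial_t\phi=\hat y_l*F_k-\sum_{l'=1}^d(\partial_{l'}\hat y_l)*T_{l'k}.
\]
We take $\beta(t)=\|F(t,\cdot)\|_{L^1}$, whose $L^2$ norm is $O(Z)$ by \eqref{F} and Lemma \ref{ell}. If $d\ge2$, the other terms are $O(|y|^{-1}*|T|)$. If $d=1$ they are $O(|T|)=O(\varrho+\varrho^h)$, which is $O(Z)$ in $L^4$.

Since $F=F(v_i)+F(v_j)^h$, Lemma \ref{force} bounds \eqref{inter} by $C\Xi$. Expanding
\[
\det\tilde T=\det\tilde S-\tfrac14\Delta\tilde\rho\,\tr\tilde S+\tfrac1{16}(\Delta\tilde\rho)^2,
\]
we conclude that
\begin{equation}\label{det}
\iint\det\tilde S+\frac14\iint\nabla\tilde\rho\cdot\nabla\tr\tilde S\le C\Xi.
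\end{equation}

\emph{Step 2: $\det\tilde S$ controls the current.}
The matrix $\tilde S$ is the Gram matrix of $\partial_tU$ and $\partial_\sigma U$ in $L^2$ of the hyperplane, viewed as a real Hilbert space. Let $a,b$ be scalar components of $U$, and $J=J(a,b)$. Then
\[
\partial_t\tilde J_\sigma-\partial_\sigma\tilde J_t=2i\int_{y\cdot\omega=\sigma}\big(\partial_ta\,\overline{\partial_\sigma b}-\partial_\sigma a\,\overline{\partial_tb}\big).
\]
This is an alternating real bilinear form in the same two vectors. Replacing the second vector by its component orthogonal to the first, we bound it by $4(\det\tilde S)^{1/2}$.

The divergence of $(\tilde J_t,\tilde J_\sigma)$ is $\widetilde{\dv J}$, and
\[
\dv J=i\big((D^2-1)a\,\bar b-a\,\overline{(D^2-1)b}\big).
\]
This function has bounded spectrum and $2s<d$. Thus, by Lemma \ref{ell},
\[
\tn{\dv J}^2\lesssim\|\dv J\|^2_{L^2_tL^1_y}\lesssim(\|f\|^2+\epsilon^2\Phi)\Phi\lesssim\Xi.
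\]
In $L^2(\RR^2)$ the gradient of a vector field is controlled by its divergence and curl. So \eqref{radon} yields
\begin{equation}\label{curr}
\tn{\nabla J_t(v_i,v_j^h)}^2\le C_0\iint\det\tilde S+C\Xi .
\end{equation}

\emph{Step 3: the case $j=i$.}
Let $m$ be a polynomial of degree at most two, with bounded coefficients, vanishing at $(e_i,e_i)$. Cutting it off at scale $\kappa$, we can take $\|k\|_{L^1}\le C_0\kappa$ in \eqref{super}. Therefore $\tn{\nabla m[v_i,v_i^h]}\le C_0\kappa Y_{i,e}$. Up to terms of this form and their translates,
\[
J_t(v_i,v_i^h)=2(e\cdot e_i)\,v_i\otimes\overline{v_i^h},\qquad S=\rho\,e_i\otimes e_i.
\]
The first relation gives $(2\delta-C_0\kappa)Y_{i,e}\le\sup_h\tn{\nabla J_t(v_i,v_i^h)}$. The main term of the second contributes a nonnegative amount to the second integral in \eqref{det}, so that integral is at least $-C_0\kappa Y_{i,e}^2$. Now \eqref{det} and \eqref{curr} give
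\[
Y_{i,e}^2\le C_0\kappa Y_{i,e}^2+C\Xi.
\]
Since $\kappa$ is small, $Y^2\lesssim\Xi$.

\emph{Step 4: general $i,j$.}
The second integral in \eqref{det} is $O(Y^2)=O(\Xi)$. Since $s\ge0$, \eqref{curr} implies $\|e\cdot J(v_i,v_j^h)\|^2_{\dot H^{1-s}}\lesssim\Xi$. All directions near the bisector of $e_i$ and one of $\pm e_j$ are admissible for both indices. Choosing a basis among them gives $X^2\lesssim\Xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Apply Lemma \ref{force} to $\phi=\min(1,\max(0,t-t_0))$. It gives
\[
\int_{t_0<t<t_0+1}T_{tt}(v_i)\lesssim\NN+\epsilon Z.
\]
Here $\int T_{tt}\,dy=\|D_tv_i\|_{L^2_y}^2-\frac14\partial_t^2\|v_i\|_{L^2_y}^2$. Bernstein's inequality in $t$ gives
\[
\|(D_t-e\cdot e_i)^kv_i\|_{L^\infty_tL^2_y}\le C_0\kappa^k\Phi_{i,e}^{1/2},\qquad k=1,2.
\]
So the integral above is at least $\delta^2\|v_i(t_0,\cdot)\|^2-C_0\kappa\Phi_{i,e}$. Taking the supremum over $t_0$, we get $\Phi\lesssim\NN+\epsilon Z$. With Lemma \ref{bil} this gives $Z^2\lesssim Z(\NN+\epsilon Z)$. For small $\epsilon$ we conclude that
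\begin{equation}\label{Z}
Z\lesssim\NN.
\end{equation}
Estimate \eqref{apriori} follows from \eqref{rho} and Lemma \ref{ell}.

For \eqref{slab} take $\phi=\varphi(t/R)$, where $\varphi$ is smooth and nondecreasing, zero on $(-\infty,1/4]$, eventually constant, and $\varphi'>0$ on $[1/2,4]$. This is a bounded multiple of an $e$-weight. As for any smooth weight depending only on $t$,
\begin{equation}\label{flux}
-\int\phi F_t(v_i)=\int\phi'|\partial_tv_i|^2-\frac14\int\phi'''|v_i|^2 .
\end{equation}
Hence Lemma \ref{force} bounds $R^{-1}\int_{R/2<t<4R}|\partial_tv_i|^2$ by the right side of \eqref{slab}. Finally, $|v_i|^2\lesssim(|\partial_tv_i|^2)^\sharp$ by admissibility, and translations by $|h|>R/2$ contribute $O(R^{-2}\Phi)$.
\end{proof}

\section{Resolvent estimates and resonance-free strips}\label{sec_res}
In this section $A\in\dot H^s$ has arbitrary norm.

\begin{lemma}\label{comp}
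Suppose $\mu_k>0$, $|\eta_k|\le1$ and $(P_{A_{\mu_k}}-1-i\eta_k)u_k=f_k$, with $u_k$ in the operator domain, $\|u_k\|_{\BB^*}=1$ and $\|f_k\|_\BB\to0$. Then along a subsequence $\mu_k\to\mu\in(0,\infty)$ and $u_k\to u$ in $L^2_{\rm loc}$, where $u(\mu\,\cdot)\in\BB$ is a nonzero eigenfunction of $P_A$. If all $f_k$ vanish, the convergence holds in $L^2$.
\end{lemma}
\begin{proof}
By \eqref{Nbound}, $\NN_k=\NN(u_k,f_k+i\eta_ku_k)\to0$. By \eqref{small} and \eqref{apriori}, the $\mu_k$ are bounded. Using \eqref{cacc} and local compactness, we may assume $\mu_k\to\mu\ge0$ and $u_k\to u$ in $L^2_{\rm loc}$.

The dilates of $\theta$ are uniformly bounded multipliers on $\dot H^s$, and $C_c^\infty$ is dense there. Hence
\[
\epsilon(R)=\sup_k\|(1-\theta(2x/R))A_{\mu_k}\|_{\dot H^s}\to0\quad\text{as }R\to\infty.
\]
For large $R$, Proposition \ref{key} therefore applies to $u_k'=(1-\theta(x/R))u_k$ with this truncated potential. Put
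\[
m_k(r)=\frac1r\int_{r<|x|<2r}|u_k|^2,\qquad b_k(R)=m_k(R/2)+m_k(R)+m_k(2R)+\NN_k.
\]
By \eqref{cacc}, the commutator $c_k$ created by the cutoff satisfies $\|c_k\|_\BB^2\lesssim b_k(R)$. The quantity $\NN_k'$ attached to $u_k'$ thus satisfies $\NN_k'\lesssim b_k(R)+b_k(R)^{1/2}\|u_k'\|_{\BB^*}$. By \eqref{apriori},
\[
\|u_k'\|_{\BB^*}^2+\NN_k'\lesssim b_k(R).
\]
If $u=0$, this forces $\|u_k\|_{\BB^*}\to0$. So $u\ne0$.

For each $i$, the annulus $r<|x|<2r$ is covered by boundedly many slabs $r'<x\cdot e<2r'$, with $e$ admissible and $r'\sim r$. If $r\ge C_1R$ with $C_1$ large, the corresponding half-spaces in \eqref{slab} lie in $|x|>4R$. As $c_k$ is supported in $|x|\le2R$, we have $\|1_{|x|>4R}c_k^\sharp\|_\BB\lesssim R^{-1}\|c_k\|_\BB$. So \eqref{slab} and the bound on $w$ give
\begin{equation}\label{tail}
\sup_{r\ge C_1R}m_k(r)\lesssim\NN_k+(\epsilon(R)+R^{-1})b_k(R).
\end{equation}
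Let $k\to\infty$ and iterate in $R$. Since $\epsilon(R)\to0$, the mass of $u$ in $r<|x|<2r$ decays faster than any power of $r$. In particular $u\in\BB\subset L^2$. If all $f_k$ vanish, then $\NN_k=0$ and this decay holds uniformly for the $u_k$, so $u_k\to u$ in $L^2$.

If $\mu=0$, then $A_{\mu_k}\to0$ in $L^n_{\rm loc}(\RR^n\setminus0)$. Thus $u\in L^2$ solves the free Helmholtz equation outside the origin. Rellich's theorem and analyticity give $u=0$, a contradiction. Hence $\mu>0$. The functions $u_k(\mu_k\,\cdot)$ are locally bounded in the form domain of $P_A$, so $u(\mu\,\cdot)$ lies locally in that domain. By \eqref{cacc} it lies in $\dom^1$, and it is an eigenfunction with eigenvalue $\mu^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\|A\|_{\dot H^s}$, estimates \eqref{apriori} and \eqref{Nbound} give \eqref{unit} for all $\mu$, and exclude positive eigenvalues. For arbitrary $A$ they give \eqref{unit} for large $\mu$, by \eqref{small}. Zero is never an eigenvalue, by \eqref{kato}.

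An infinite orthogonal sequence of eigenfunctions would contradict the last assertion of Lemma \ref{comp}. Applied to a constant sequence, the lemma shows that each eigenfunction lies in $\BB$. It also lies in $\dot\BB^*$, by \eqref{kato}. Hence $\Pi$ is bounded on $\dot\BB$.

Suppose \eqref{unit} failed to hold uniformly on the rescaled range of $\Pi$. We would get a sequence as in Lemma \ref{comp} with $u_k(\mu_k\,\cdot)$ orthogonal to every eigenfunction. This sequence is bounded in $\BB^*$ and converges locally to an eigenfunction in $\BB$. That eigenfunction would be orthogonal to itself, which is impossible. This proves \eqref{res}. By Stone's formula, the spectrum on the range of $\Pi$ is absolutely continuous.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strip}]
By scaling assume $\supp A\subset B(0,1)$. Local compactness makes $P_A$ a black box Hamiltonian \cite[Chapter 4]{DZ}. At a resonance $\lambda$ there is a nonzero outgoing solution, which satisfies
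\[
(1-\theta_1)u=-R_0(\lambda)[D^2,\theta_1]u .
\]
Here $\theta_1\in C_c^\infty(B(0,3/2))$ equals $1$ near the closed unit ball, and $R_0$ is the free resolvent. Suppose there are resonances with $\mu=\re\lambda\to\infty$ and $-M\le\im\lambda\le0$. Rescale by $\mu$ and normalize so that $\|u\|^2_{L^2(B(0,2\mu))}=\mu$. Then $u'=\theta(x/4\mu)u$ satisfies
\[
(P_{A_\mu}-1)u'=\gamma u'+c,\qquad|\gamma|\le3M/\mu,
\]
where $c$ is the commutator term. The free cutoff resolvent is $O_M(1/|\lambda|)$ in the strip. Hence $\|u'\|^2\le C_M\mu$ and $\|c\|^2\le C_M/\mu$. Apply Section \ref{sec_bil} to $u'$. By \eqref{small} and \eqref{Z}, $\epsilon Z=o(1)$ and $\|w\|=O(1)$.

Off the diagonal, the kernel of $R_0(\lambda)$ is $e^{i\lambda|x-x'|}$ times a symbol. If $4\le|x|\le8$ and $|x'|\le3/2$, then $\xi=(x-x')/|x-x'|$ satisfies $x\cdot\xi>3.7$. Take $e=e_i$. By non-stationary phase, $\chi_i(D)c=O(\mu^{-\infty})$ in $L^2(t<3.5\mu)$.

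Let $\phi=\varphi(t/\mu)$, where $\varphi$ is smooth and nonincreasing, constant near $-\infty$, and equal to $e^{-L\tau}$ for $\tau\ge-10$. For fixed $L$, Lemma \ref{force} and \eqref{flux} give
\[
\frac L\mu\int\phi|\partial_tv_i|^2\le\frac{CM}\mu\int\phi|v_i|^2+C_Me^{-3L}+o(1).
\]
We used that $v_i$ is negligible for $t<-10\mu$, and that $\phi^\sharp\le C\phi+O_L(\mu^{-1})$. The latter also gives $\int\phi|v_i|^2\le C\int\phi|\partial_tv_i|^2+o(\mu)$. The constants $C$ and $C_M$ do not depend on $L$. For large $L$ we absorb the first term on the right and obtain
\[
\mu^{-1}\|v_i\|^2_{L^2(B(0,2\mu))}\le C_Me^{-L}+o(1).
\]
Summing over $i$ contradicts the normalization once $L$ is large.
\end{proof}

\section{Aharonov--Bohm solenoids}\label{sec_AB}
\begin{proof}[Proof of Theorem \ref{AB}]
If \eqref{unit} fails at high energy, there are solutions $u_k$ with $\mu_k\to\infty$, $\|u_k\|_\MM=1$ and $\|f_k\|_\BB\to0$. By \eqref{Nbound}, $\NN(u_k,f_k+i\eta_ku_k)\to0$. By local compactness we may assume that $u_k(\cdot+\mu_kp)\to u^p$ in $L^2_{\rm loc}$ for each $p\in\Sigma$. The limit solves $(P_{A^{\alpha_p}}-1)u^p=0$ off the origin. It lies in $\MM$, and in $L^q_{\rm loc}$ for all $q<\infty$ by \eqref{kato}. Call $p$ \emph{active} if $u^p\ne0$.

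\emph{Step 1: some pole is active.}
For large $K$ let
\[
u_k^K=\Big(1-\sum_p\theta\big((x-\mu_kp)/K\big)\Big)u_k.
\]
In its equation we may replace each $A^{\alpha_p}$ by $(1-\theta(2x/K))A^{\alpha_p}$, which is regular of size $O(K^{-1/4})$. Thus Proposition \ref{key} applies with $\epsilon\lesssim K^{-1/4}+o(1)$. By \eqref{cacc}, the commutator at $p$ has $L^2$ norm at most $CK^{-1}\|u^p\|_{L^2(B(0,3K))}+o(1)$. Its contribution to $\NN$ is therefore $O(1)$, uniformly in $K$, and is $o(1)$ if $p$ is inactive. If no pole were active, \eqref{apriori} would give $\|u_k\|_\MM\to0$.

\emph{Step 2: an extreme active pole.}
Let $p$ be an extreme point of the convex hull of the active poles, and write $u=u^p$, $\alpha=\alpha_p$. There is an open arc of unit vectors $e$ with $(p'-p)\cdot e<0$ for all other active $p'$. Choose $\delta$ so small that, as $e$ runs through this arc, the sets $\{\omega\in\mathbb S^1:\omega\cdot e>2\delta\}$ cover an arc $I$ of length greater than $\pi$.

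Move the origin to $\mu_kp$ and apply \eqref{slab} to $u_k^K$ with such an $e$. The commutators at active poles are supported in $t\le2K$. Their contribution to the integral over $t>R/4$ therefore tends to zero as $R\to\infty$, uniformly in $k$. Letting first $k\to\infty$, Fatou's lemma gives
\[
\limsup_{R\to\infty}\frac1R\int_{R<t<2R}|\chi_i(D)u|^2\lesssim K^{-1/4}
\]
whenever $e$ is admissible for $i$. Here we dropped the cutoff, which changes $u$ only by a function in $L^2$. Since $K$ is arbitrary, the limit is zero.

\emph{Step 3: the far field.}
In polar coordinates $x=r\omega$, $\omega=e^{i\vartheta}$, the local $L^q$ bounds exclude the singular Bessel solutions. Hence
\[
u=\sum_{m\in\mathbb Z}c_mJ_{|m-\alpha|}(r)e^{im\vartheta}.
\]
The large $r$ asymptotics of $J_\nu$ and the bound in $\MM$ give $\sum|c_m|^2<\infty$. Define
\[
a_\pm(\vartheta)=(2\pi)^{-1/2}e^{\mp i\pi/4}\sum_mc_me^{\mp i\pi|m-\alpha|/2}e^{im\vartheta}.
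\]
Then
\[
\chi_i(D)u=r^{-1/2}\big(e^{ir}\chi_i(\omega)a_++e^{-ir}\chi_i(-\omega)a_-\big)+u',\qquad\|u'\|^2_{L^2(B(0,R))}=o(R).
\]
For finite sums this follows from the same asymptotics and stationary phase. The general case follows by density, using the standard bound $\sup_{\nu\ge0,R>0}R^{-1}\int_0^RJ_\nu(r)^2r\,dr<\infty$. By Step 2, $a_+=a_-=0$ almost everywhere on $I$.

Write $a_-(\vartheta+\pi)=b_1+b_2$, where $b_1$ contains the modes $m>\alpha$ and $b_2$ the modes $m<\alpha$. Comparing coefficients gives
\[
ia_+=e^{i\pi\alpha}b_1+e^{-i\pi\alpha}b_2.
\]
Both combinations of $b_1$ and $b_2$ vanish on $I\cap(I+\pi)$, which contains an arc. Since $\sin\pi\alpha\ne0$, both $b_1$ and $b_2$ vanish there. By the theorem of F.~and M.~Riesz, an $L^2$ function with one-sided Fourier series that vanishes on an arc is zero. Hence $u=0$, although $p$ is active. This contradiction proves the theorem.
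\end{proof}

\section{Local smoothing estimates}\label{sec_ls}
\begin{proof}[Proof of Corollary \ref{smooth}]
Let $G_R=R^{-1/2}1_{B(0,R)}$, and let $\mathcal E(E)$ be the spectral resolution of $P_A$. By \eqref{res} and Stone's formula,
\[
E^{1/2}\|G_R\,\mathcal E'(E)\Pi\,G_R\|_{L^2\to L^2}\le C
\]
uniformly in $R$, for almost every $E>0$. Plancherel's theorem in time and the $TT^*$ argument give \eqref{gls}.

For \eqref{lls}, the high energy estimate and \eqref{cacc} bound $\chi R_A(\lambda)\chi:L^2\to\dom^1$ uniformly for $|\lambda|\ge\lambda_0$. By duality and interpolation it is uniformly bounded from $\dom^{-1/2}$ to $\dom^{1/2}$. Kato's smoothing theorem \cite[Theorem XIII.30]{RS} then gives \eqref{lls}, even on the whole time axis, for data with spectrum in $[\lambda_0^2,\infty)$. The remaining part of the solution is bounded in $\dom^1$ by $C\|u_0\|$ at each time.
\end{proof}

\appendix
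\section{Trapping below the critical regularity}\label{app}
\begin{proof}[Proof of Theorem \ref{sharp}]
Use coordinates $x=(r\cos\vartheta,r\sin\vartheta,x')$, and let $e_\vartheta$ be the unit angular vector. For a large integer $m$ put $z=m^{2/3}(r-1,x')\in\RR^d$ and $K=\log m$. Define $A^{(m)}=a_me_\vartheta$, where
\[
a_m=\theta\Big(\frac z{2K}\Big)\Big[\frac mr-\Big(m^2+\frac1{4r^2}+m^{4/3}(|z|^2-d)\Big)^{1/2}\Big].
\]
On functions $r^{-1/2}e^{im\vartheta}\psi(r,x')$, the operator $P_{A^{(m)}}$ acts on $\psi$ as
\[
-\Delta_{r,x'}-\frac1{4r^2}+\Big(\frac mr-a_m\Big)^2.
\]
For $|z|\le2K$ this equals $m^2+m^{4/3}(-\Delta_z+|z|^2-d)$. Consequently
\[
u_m=\theta(z/K)\,r^{-1/2}e^{im\vartheta}e^{-|z|^2/2}
\]
satisfies $\|(P_{A^{(m)}}-m^2)u_m\|=O(m^{-\infty})\|u_m\|$.

Taylor expansion gives $|\nabla^jA^{(m)}|\le C_jK^2m^{(1+2j)/3}$, and the support has measure $O(K^dm^{-2d/3})$. By interpolation,
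\[
\|A^{(m)}\|_{W^{\sigma,p}}\lesssim K^{d+2}\,m^{(1+2\sigma-2d/p)/3}.
\]
The exponent is negative exactly when $\sigma<d/p-1/2$.

Take $m_k=2^{k^2}$ and $A(x)=\sum_{k\ge k_0}2^kA^{(m_k)}(2^kx)$. For large $k_0$ the summands have disjoint supports, accumulating only at the origin. Rescaling changes each norm by at most $2^{Ck}$, so the series converges in all the stated spaces. With $\lambda_k=2^km_k$, the functions $\psi_k=u_{m_k}(2^k\cdot)$ satisfy
\[
\|(P_A-\lambda_k^2)\psi_k\|=O(\lambda_k^{-\infty})\|\psi_k\|.
\]
If $\chi=1$ on $B(0,1)$, then $\chi(P_A-\lambda_k^2-i\eta)^{-1}\chi$ maps $(P_A-\lambda_k^2-i\eta)\psi_k$ to $\psi_k$. Letting $\eta\to0$ proves the theorem.
\end{proof}

\begin{thebibliography}{CKSTT}
\bibitem[Ag]{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa 2 (1975).
\bibitem[BVZ]{BVZ} J. A. Barcel\'o, L. Vega, M. Zubeldia, \emph{The forward problem for the electromagnetic Helmholtz equation with critical singularities}, arXiv:1211.1030.
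\bibitem[CCL]{CCL} J. Colliander, M. Czubak, J. Lee, \emph{Interaction Morawetz estimate for the magnetic Schr\"odinger equation and applications}, arXiv:1112.4452.
\bibitem[CGT]{CGT} J. Colliander, M. Grillakis, N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).
\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\RR^3$}, Comm. Pure Appl. Math. 57 (2004).
\bibitem[DA]{DA} P. D'Ancona, \emph{On large potential perturbations of the Schr\"odinger, wave and Klein--Gordon equations}, arXiv:1706.04840.
\bibitem[DZ]{DZ} S. Dyatlov, M. Zworski, \emph{Mathematical theory of scattering resonances}, AMS, 2019.
\bibitem[EGS]{EGS} M. B. Erdo\u gan, M. Goldberg, W. Schlag, \emph{Strichartz and smoothing estimates for Schr\"odinger operators with almost critical magnetic potentials in three and higher dimensions}, Forum Math. 21 (2009).
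\bibitem[FS]{FS} R. L. Frank, B. Simon, \emph{Eigenvalue bounds for Schr\"odinger operators with complex potentials. II}, J. Spectr. Theory 7 (2017).
\bibitem[FV]{FV} L. Fanelli, L. Vega, \emph{Magnetic virial identities, weak dispersion and Strichartz inequalities}, Math. Ann. 344 (2009).
\bibitem[HSU]{HSU} H. Hess, R. Schrader, D. A. Uhlenbrock, \emph{Domination of semigroups and generalization of Kato's inequality}, Duke Math. J. 44 (1977).
\bibitem[IJ]{IJ} A. D. Ionescu, D. Jerison, \emph{On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials}, Geom. Funct. Anal. 13 (2003).
\bibitem[IT]{IT} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi 11 (2023).
\bibitem[LSV]{LSV} A. Larra\'in-Hubach, J. Shapiro, G. Vodev, \emph{Resolvent estimates for the Schr\"odinger operator with $L^\infty$ electric and magnetic potentials and applications to the local energy decay}, arXiv:2604.09936.
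\bibitem[MPS]{MPS} C. J. Mero\~no, L. Potenciano-Machado, M. Salo, \emph{Resolvent estimates for the magnetic Schr\"odinger operator in dimension $n\ge2$}, arXiv:1904.00693.
\bibitem[PV]{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[RS]{RS} M. Reed, B. Simon, \emph{Methods of modern mathematical physics IV}, Academic Press, 1978.
\bibitem[Se]{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem[SS]{SS} H. F. Smith, C. D. Sogge, \emph{On Strichartz and eigenfunction estimates for low regularity metrics}, Math. Res. Lett. 1 (1994).
\bibitem[St]{St} E. M. Stein, \emph{Note on singular integrals}, Proc. Amer. Math. Soc. 8 (1957).
\bibitem[V]{V} G. Vodev, \emph{Resolvent estimates for the magnetic Schr\"odinger operator}, Anal. PDE 7 (2014).
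\bibitem[Y]{Y} M. Yang, \emph{Resolvent estimates for the magnetic Hamiltonian with singular vector potentials and applications}, arXiv:2112.10019.
\bibitem[YZ]{YZ} M. Yang, J. Zhang, \emph{Strichartz estimates for Schr\"odinger equations with the multipole Aharonov--Bohm Hamiltonian}, arXiv:2605.24361.
\end{thebibliography}
\end{document}
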